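\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\F}{\mathbf F}
\newcommand{\I}{\mathbf I}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\f}{\mathbf f}
\newcommand{\id}{\boldsymbol i}
\newcommand{\dis}[1]{\langle #1\rangle}
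\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title[Partial regularity in incompressible elasticity]{Partial regularity of energy minimizers in three-dimensional incompressible elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that energy minimizers in three-dimensional incompressible finite elasticity are of class $C^{1,\gamma}$ on an open set of full measure. The loads may have any size, and the class of materials contains Ogden's model of rubber. The result also holds for compressible energies that blow up as the Jacobian tends to zero. In pure traction problems with vanishing loads, the strains converge locally in H\"older norms to those of linearized elasticity.
\end{abstract}
\maketitle

\section{Introduction}

Let a bounded open set $\Omega\subset\R^3$ be the reference configuration of a hyperelastic body with strain energy density $\W$. Under dead loads $\f$ and $\mathbf g$, a stable state is a deformation $\y:\Omega\to\R^3$ which minimizes
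\[
\int_\Omega\W(\nabla\y)\,dx-\int_\Omega\f\cdot\y\,dx-\int_{\partial\Omega}\mathbf g\cdot\y\,d\mathcal H^2 .
\]
The constraint is $\det\nabla\y=1$ for an incompressible material and $\det\nabla\y>0$ for a compressible one. For polyconvex densities, Ball's theory \cite{B77} provides minimizers in Sobolev spaces.

Suppose that the loads are multiplied by a small parameter $h$. For the incompressible pure traction problem, Mainini and Percivale \cite{MP} proved that the infinitesimal strains of the rescaled displacements $(\y_h-x)/h$ converge weakly to the strain given by linearized elasticity. Weak convergence leaves some basic questions open. It does not tell whether the strain is small at a given point, or whether $\y_h$ solves the equilibrium equations in any part of the body.

Our purpose is to show that linearization is valid \emph{locally}, at all small scales near almost every point, whatever the size of the loads. We prove that
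\begin{equation}\label{goal}
\y\in C^{1,\gamma}_{\rm loc}(\Omega_0,\R^3)\quad\text{for an open set $\Omega_0\subset\Omega$ with }|\Omega\setminus\Omega_0|=0,
\end{equation}
and that the equilibrium equations hold locally in $\Omega_0$ with a H\"older continuous pressure. Nothing is assumed about the minimizer beyond finiteness of its energy. For vanishing loads it follows that the singular set leaves every compact subset of $\Omega$, and that the convergence in \cite{MP} holds locally in $C^{0,\gamma}$.

\medskip

Without a constraint on the determinant, \eqref{goal} is the theorem of Evans \cite{Ev}; see also \cite{AF,EG87}, and \cite{FH} for polyconvex models. The proofs compare $\y$ with a convex combination of $\y$ and a smooth map. Such a combination satisfies neither $\det=1$ nor $\det>0$, so its energy is infinite. Our key step is a \emph{cut-off theorem} (Theorem \ref{cutoff}). It joins a Sobolev deformation that is close to the identity to the identity itself, across a thin layer and within the constraint. Up to lower order terms, the cost is a fixed multiple of the energy near the layer.

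The construction has three parts. First, we pull the deformation back by an immersion of the layer which expands more and more as one of the two faces is approached. This adapts the immersion trick of Kirby \cite{Ki,EK} and its hyperbolic version due to Sullivan \cite{Su}. It produces the identity on that face, but leaves infinitely many holes. Second, we fill the holes. The usual topological constructions compose the deformation with its inverse, which destroys integrability. Instead, we surround the preimage of a ball by a sequence of least area spheres, and we contract it to a point by a quantitative form of Brown's proof of the Schoenflies theorem \cite{Br}. In this way the rough map is composed only with locally bi-Lipschitz maps, and the contraction is fast enough to pay for their distortion. Third, we restore incompressibility by solving a Jacobian equation.

\medskip

Regularity of minimizers under the physical constraints is among the open problems collected by Ball \cite{B02}. For incompressible materials, partial regularity and the existence of a pressure are stated as open problems in \cite{CK}. The closest results are conditional. In the plane, Bauman, Owen and Phillips \cite{BOP} proved smoothness of minimizers that belong to $W^{2,r}$ with $r>2$, and Evans and Gariepy \cite{EG} proved partial regularity of area-preserving minimizers that are Lipschitz and nondegenerate. Chaudhuri and Karakhanyan \cite{CK} derived the equilibrium equations under extra integrability. For small regular data in compressible displacement problems, Zhang \cite{Zh} identified minimizers with the solutions given by the implicit function theorem. We know of no earlier unconditional partial regularity theorem in three dimensions under either constraint. The recent solution of the Ball--Evans problem in dimension three \cite{OA} concerns approximation of homeomorphisms in the $W^{1,p}$ norm, and is not used here. On variational linearization we refer also to \cite{DNP,JS,MP2,MM}.

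\subsection*{Plan of the paper} Section 2 contains the assumptions and the results, and Section 3 lists the tools taken from the literature. In Section 4 we contract preimages of balls, and in Section 5 we fill a hole. The cut-off theorem is proved in Section 6, and the main results in Section 7.

\section{Main result}

We treat two cases together. In the \emph{incompressible case} we let $\GG=SL(3)$, and $\LL$ is the space of trace-free matrices. In the \emph{compressible case} we let $\GG=GL_+(3)=\{\det\F>0\}$ and $\LL=\R^{3\times3}$. The identity map is denoted by $\id$.

\subsection*{Assumptions on the elastic energy density}
Let $\W:\GG\to[0,+\infty)$ be smooth. We assume that there are $p>3$ and $C>0$ such that, for all $\F\in\GG$ and $\A\in\LL$,
\begin{equation}\label{W1}\tag{$\W1$}
|\F|^p+\frac{|\cof\F|^2}{\det\F}\le C(1+\W(\F)),
\end{equation}
\begin{equation}\label{W2}\tag{$\W2$}
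\Big|\frac d{ds}\W(e^{s\A}\F)\big|_{s=0}\Big|+\Big|\frac d{ds}\W(\F e^{s\A})\big|_{s=0}\Big|\le C|\A|(1+\W(\F)).
\end{equation}
Condition \eqref{W2} consists of the two stress bounds used in \cite{B02}. A map $\y\in W^{1,p}(U,\R^3)$ is \emph{admissible} on $U$ if $\nabla\y\in\GG$ a.e.\ and $\W(\nabla\y)\in L^1(U)$.

The last assumption is strong quasiconvexity within the constraint. For every compact $\K\subset\GG$ there is $\nu>0$ such that
\begin{equation}\label{W3}\tag{$\W3$}
\int_{B_1}\big(\W(\F\nabla\z)-\W(\F)\big)\,dx\ge\nu\int_{B_1}|\nabla\z-\I|^2\,dx
\end{equation}
for all $\F\in\K$ and all admissible $\z$ with $\z=\id$ near $\partial B_1$.

In the incompressible case we extend $\W$ to $GL_+(3)$ by $\W(\F):=\W((\det\F)^{-1/3}\F)$. In both cases we set, for $\F\in GL_+(3)$,
\[
\G(\F):=1+\W(\F)+|\F|^p+\frac{|\cof\F|^2}{\det\F},\qquad \V(\F):=\min\{1,|\F-\I|^2\}\,\G(\F).
\]
By \eqref{W1}, $\G$ is comparable with $1+\W$ on $\GG$.

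\subsection*{Assumptions on the external forces}
Let $\f\in L^\infty(\Omega,\R^3)$. An admissible map $\y$ on $\Omega$ is a \emph{local minimizer} if
\[
\int_B\big(\W(\nabla\y)-\f\cdot\y\big)\,dx\le\int_B\big(\W(\nabla\z)-\f\cdot\z\big)\,dx
\]
for every ball $B\subset\subset\Omega$ and every admissible $\z$ on $B$ with $\z=\y$ near $\partial B$. Minimizers of traction, displacement and mixed problems all have this property.

\subsection*{Statement of the main result}
For $\F\in\GG$ and $B_r(x_0)\subset\subset\Omega$ we define the excess
\[
E(x_0,r,\F):=\frac1{|B_r|}\int_{B_r(x_0)}\V(\F^{-1}\nabla\y)\,dx .
\]

\begin{theorem}\label{main}
Assume \eqref{W1}, \eqref{W2}, \eqref{W3}, and let $\y$ be a local minimizer.
\begin{itemize}
\item[i)] Let $\K\subset\GG$ be compact and let $\gamma\in(0,1)$. There are $\eps_*,C>0$, depending only on $\W,\K,\gamma$, with the following property. If $\F\in\K$, $B_r(x_0)\subset\subset\Omega$ and
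\[
\eps:=E(x_0,r,\F)^{1/2}+r\|\f\|_{L^\infty}\le\eps_*,
\]
then
\[
\|\nabla\y-\F\|_{L^\infty(B_{r/2}(x_0))}+r^\gamma[\nabla\y]_{C^{0,\gamma}(B_{r/2}(x_0))}\le C\eps .
\]
\item[ii)] There is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ on which $\y$ is a local diffeomorphism of class $C^{1,\gamma}$ for every $\gamma<1$. Near each point of $\Omega_0$,
\begin{equation}\label{EL}
\dv\big(D\W(\nabla\y)-\pi\cof\nabla\y\big)+\f=0
\end{equation}
in distributions, with $\pi\in C^{0,\gamma}$ in the incompressible case and $\pi=0$ otherwise.
\end{itemize}
\end{theorem}

The second result concerns the problem studied in \cite{MP}. Let $\Omega$ be a bounded connected Lipschitz set and let $\mathbf g\in L^{4/3}(\partial\Omega,\R^3)$. Put $\mathbb E(\vv):=\frac12(\nabla\vv+\nabla\vv^T)$ and $\mathcal L(\vv):=\int_\Omega\f\cdot\vv\,dx+\int_{\partial\Omega}\mathbf g\cdot\vv\,d\mathcal H^2$. The conditions on the loads in \cite{MP} are
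\begin{equation}\label{loads}\tag{$\mathcal L$}
\mathcal L(\vv)=0\ \text{ if }\mathbb E(\vv)=0,\qquad \mathcal L(\A^2x)<0\ \text{ for every skew-symmetric }\A\ne0 .
\end{equation}
Let $\vv_*$ minimize $\frac12\int_\Omega D^2\W(\I)[\mathbb E(\vv),\mathbb E(\vv)]\,dx-\mathcal L(\vv)$ among divergence-free $H^1$ fields.

\begin{theorem}\label{lin}
In the incompressible case, assume \eqref{W1}, \eqref{W2}, \eqref{W3} and \eqref{loads}. Assume also that $\W$ is frame indifferent, that $\W(\I)=0$, and that $\W\ge c\dist^2(\cdot,SO(3))$ on $SL(3)$ for some $c>0$. Let $\y_h$ minimize $\int_\Omega\W(\nabla\y)\,dx-h\mathcal L(\y)$ among admissible maps, and let $\vv_h:=(\y_h-\id)/h$. If $\Omega'\subset\subset\Omega$ and $\gamma<1$, then $\y_h\in C^{1,\gamma}(\overline{\Omega'})$ for all small $h>0$, and
\[
\mathbb E(\vv_h)\to\mathbb E(\vv_*)\quad\text{in }C^{0,\gamma}(\overline{\Omega'})\quad\text{as }h\to0 .
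\]
\end{theorem}

Some comments on the assumptions are in order.

\begin{remark}\rm
Consider the incompressible Ogden densities
\[
\W(\F)=\sum_i a_i\big(\Tr(\F^T\F)^{\alpha_i/2}-3\big)+\sum_j b_j\big(\Tr(\F^T\F)^{-\beta_j/2}-3\big),
\]
with $a_i,b_j>0$ and $\alpha_i,\beta_j\ge1$. Let $p:=\alpha_1=\max_i\alpha_i$. Condition \eqref{W1} holds if $p\ge4$, and also if $p>3$ and some $\beta_j\ge2$. Condition \eqref{W2} holds because multiplication by $e^{s\A}$ changes each singular value by a factor of at most $e^{|s||\A|}$.

To check \eqref{W3}, let $s_0$ be the minimum point of $s^p-\eta s^2$ on $(0,\infty)$. Take $\eta>0$ so small that $s_0$ lies below all singular values of matrices in $\K$. The function which equals $s^p-\eta s^2$ for $s\ge s_0$ and is constant on $[0,s_0]$ is convex and nondecreasing. By \cite{B77}, $\W-a_1\eta|\cdot|^2$ therefore lies above a polyconvex function which agrees with it on $\K$. So the left side of \eqref{W3} is at least $a_1\eta\int|\F(\nabla\z-\I)|^2dx$.

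This covers Ogden's fit for vulcanized rubber \cite{Og}, whose exponents are $5$, $1.3$ and $-2$. The assumptions also hold for the Mooney--Rivlin density plus any positive multiple of $|\F|^p$, $p>3$. A compressible example is $|\F|^p+(\det\F)^{-s}$ with $s>0$ and $4/p+1/s\le1$. All these densities are polyconvex, so the existence theory of \cite{B77} applies to them.
\end{remark}

\begin{remark}\rm
The condition $p>3$ gives H\"older continuity of admissible maps, which is used throughout. The pure neo-Hookean and Mooney--Rivlin densities are therefore not covered. We make no claim at the boundary, and we do not know whether $\Omega_0=\Omega$ for Ogden materials. For general vectorial problems, even strong polyconvexity does not exclude singular minimizers \cite{GT}.
\end{remark}

\section{Notation and preliminary results}

We write $B_r=B_r(0)$, $\Sp^3=\R^3\cup\{\infty\}$, $\TT=\R^2/\mathbb Z^2$ and $\alpha:=1-3/p$. For an invertible matrix we put $\dis\A:=|\A|+|\A^{-1}|\ge2\sqrt3$. A map is \emph{orientation preserving} if it belongs to $W^{1,p}$ and its Jacobian is positive a.e. We always take its $C^{0,\alpha}$ representative. The letters $c,C$ denote positive constants which may depend on $\W$ and may change from line to line.

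\subsection*{Properties of $\G$ and $\V$}
From the definitions,
\begin{equation}\label{V0}
|\F-\I|^2+|\F-\I|^p\le C\V(\F),\qquad \G(\F)\le C(1+\V(\F)).
\end{equation}
By polar decomposition, each $\A\in\GG$ equals $e^{\A_1}e^{\A_2}$ with $\A_i\in\LL$ and $|\A_i|\le C\log\dis\A$. Integrating \eqref{W2}, and estimating the other terms of $\G$ directly, we find $m\ge1$ such that
\begin{equation}\label{Gm}
\G(\A\F\B)\le(\dis\A\dis\B)^m\,\G(\F)\qquad\text{for all }\A,\B,\F\in GL_+(3).
\end{equation}
Since $\A\F\B-\I=\A(\F-\I)\B+\A\B-\I$, \eqref{V0} and \eqref{Gm} give, after increasing $m$,
\begin{equation}\label{Vm}
\V(\A\F\B)\le(\dis\A\dis\B)^m\big(\V(\F)+|\A\B-\I|^2\big).
\end{equation}

\subsection*{Degree}
Let $\w$ be orientation preserving near the closure of a bounded open set $U$. Then $\w$ maps null sets to null sets. For a.e.\ $y\notin\w(\partial U)$, the degree $\deg(\w,U,y)$ is the number of preimages of $y$ in $U$. For bounded Borel functions $\zeta$ vanishing a.e.\ on $\w(\partial U)$,
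\begin{equation}\label{deg}
\int_U\zeta(\w)\det\nabla\w\,dx=\int_{\R^3}\zeta(y)\deg(\w,U,y)\,dy .
\end{equation}
See \cite[Chapter 5]{FG}.

\subsection*{Least area spheres}
Let $\mathcal M$ be a compact Riemannian three-manifold with strictly convex boundary and $\pi_2(\mathcal M)\ne0$. By the theorem of Meeks and Yau \cite{MY}, some map $\Sp^2\to\mathcal M$ has least area among all homotopically nontrivial maps, and it is a smooth embedding or a double cover of an embedded projective plane. The second case cannot occur if $\mathcal M\subset\R^3$.

We also use Schoen's estimate \cite{Sc}. For a two-sided stable minimal surface in a three-manifold, the second fundamental form at the centre of a relatively compact intrinsic ball is bounded in terms of the radius and of bounds for the ambient curvature and its first derivatives.

\subsection*{Existence of immersions}
We need the following case of the relative $h$-principle of Hirsch and Gromov, see \cite[Section 7.2]{EM}. Let $N$ be an open subset of $\TT\times\R$, and let $N'$ be $\R^3$ or $\TT\times\R$. Let $N_0$ be closed in $N$, and suppose that each component of $N\setminus N_0$ contains a path leaving all compact subsets of $N$. Let $\phi_0:N\to N'$ and $\A:N\to GL_+(3)$ be continuous, with $\phi_0$ smooth and $\nabla\phi_0=\A$ near $N_0$. Then $(\phi_0,\A)$ is homotopic, relative to a neighbourhood of $N_0$, to $(\phi,\nabla\phi)$ for a smooth immersion $\phi$.

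\subsection*{Jacobian and divergence equations}
Let $B$ be a ball and let $\beta\in(0,1)$. Let $J,J'\in C^{0,\beta}(\overline B)$ be positive with the same integral. By the theorem of Dacorogna and Moser \cite{DM}, \cite[Chapter 10]{CDK}, there is a $C^1$ diffeomorphism $\chi$ of $\overline B$ with
\begin{equation}\label{DM}
J(\chi)\det\nabla\chi=J',\qquad\chi=\id\ \text{ on }\partial B .
\end{equation}
Moreover, $\dis{\nabla\chi}$ is bounded in terms of $B$, $\beta$, and the H\"older norms and minima of $J,J'$.

The Bogovski\u\i\ operator of $B$ is a linear right inverse of the divergence on functions with zero mean and compact support in $B$. It produces fields with compact support in $B$, and it is bounded from $L^2$ to $H^1$ and from $C^{0,\beta}$ to $C^{1,\beta}$, see \cite{CM}.

\section{Contraction of preimages of balls}

Let $Z:=\{\frac12<|x|<8\}$. In this section and in the next one we assume that
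\begin{equation}\label{hyp}
\w\text{ is orientation preserving on }Z,\qquad|\w-\id|\le\tfrac1{10},\qquad\int_Z\V(\nabla\w)\,dx\le1 .
\end{equation}
In particular $\|\w\|_{C^{0,\alpha}(Z)}\le C$. No constant will depend on $\w$. Define the compact sets
\[
K(s):=B_1\cup\{x\in Z:|\w(x)|\le s\}\subset B_4\quad(2\le s\le3),\qquad\text{and put }s_j:=2+\tfrac1j .
\]
Fix $j\ge1$ and let $d:=s_j-s_{j+1}$. Let $X_-$ and $X_+$ be the closures in $\Sp^3$ of
\[
B_1\cup\{|\w|<s_{j+1}+d/8\}\qquad\text{and}\qquad\{|x|>7\}\cup\{|\w|>s_j-d/8\}.
\]
They are disjoint. The first is a neighbourhood of $K(s_{j+1})$, and the second is a neighbourhood of the closure of $\Sp^3\setminus K(s_j)$. We want to contract $X_-$ without moving $X_+$. We begin by separating the two sets by a sphere with polynomially bounded geometry.

\begin{lemma}\label{sphere}{\bf (Separating sphere).}
Assume \eqref{hyp}. There is $N=N(p)\ge1$ such that, for every $j$, there are $\sigma,\ell\in[cj^{-N},\frac1{100}]$ and a smoothly embedded sphere $\Sigma\subset\R^3$ with the following properties.
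\begin{itemize}
\item[i)] $\Sigma$ separates $X_-$ from $X_+$, and $\dist(\Sigma,X_\pm)\ge8\sigma$.
\item[ii)] The surface $\ell^{-1}\Sigma$ has area at most $Cj^N$. Its second fundamental form is bounded by $C$, together with its first three derivatives. In each unit ball centred on it, this surface is minimal for a metric which is close to the Euclidean one in $C^{10}$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: $X_\pm$ are connected.} The degree of $\w$ is one on $Z':=\{1<|y|<7\}$. Let $U\subset Z'$ be open and connected, and let $O$ be a component of $\w^{-1}(U)$. Then $\w(\partial O)\subset\partial U$, so $\deg(\w,O,\cdot)$ is constant on $U$. It is positive by \eqref{deg}. These degrees add up to one, so $\w^{-1}(U)$ is connected. Taking for $U$ the shells $\{1<|y|<s_{j+1}+d/8\}$ and $\{s_j-d/8<|y|<7\}$ proves the claim.

\textbf{Step 2: a singular sphere of bounded area.} Almost every $y\in Z'$ has exactly one preimage $\vv(y)$. As in \cite{Sv}, the area formula and the Piola identity give, for $\xi\in C_c^\infty(Z',\R^3)$,
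\[
\int_{Z'}\vv\dv\xi\,dy=\int_Zx\,(\dv\xi)(\w)\det\nabla\w\,dx=-\int_Z(\cof\nabla\w)^T\xi(\w)\,dx .
\]
Hence $\nabla\vv=(\nabla\w)^{-1}\circ\vv$, and
\[
\int_{Z'}|\nabla\vv|^2\,dy\le\int_Z\frac{|\cof\nabla\w|^2}{\det\nabla\w}\,dx\le C .
\]
Choose $s$ within $d/8$ of $(s_j+s_{j+1})/2$ such that $\vv\in H^1(\partial B_s)$, $\int_{\partial B_s}|\nabla\vv|^2\le C/d$ and $\w\circ\vv=\id$ a.e.\ on $\partial B_s$.

Let $\vv_\eta$ be the mollification of $\vv$ on $\partial B_s$ at scale $\eta$. We argue as in \cite{SU}. By the two-dimensional Poincar\'e inequality, the mean of $|\vv-\vv_\eta(y)|^2$ over the disc of radius $\eta$ about $y$ tends to zero, uniformly in $y$. As $\w$ is uniformly continuous, $\w\circ\vv_\eta\to\id$ uniformly. Fix $\eta$ with $|\w\circ\vv_\eta-\id|\le d/8$, and let $\Gamma:=\vv_\eta(\partial B_s)$. The map $\vv_\eta$ has area at most $a:=Cj^2$, where $C\ge1$. The values of $|\w|$ on $\Gamma$ and on $X_\pm\cap Z$ differ by at least $d/8$. So $\dist(\Gamma,X_\pm)\ge10\sigma$, where $\sigma:=cj^{-2/\alpha}$.

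\textbf{Step 3: an embedded sphere.} Choose smooth compact connected neighbourhoods $N_\pm\subset\Sp^3$ of $X_\pm$ within distance $\sigma$ of these sets. Let $\mathcal M\subset Z$ be the component of $\Sp^3\setminus\operatorname{int}(N_-\cup N_+)$ which contains $\Gamma$. The map $\w$ sends $\mathcal M$ into $\R^3\setminus\{0\}$, where $\w\circ\vv_\eta$ is homotopically nontrivial. So $\vv_\eta$ is nontrivial in $\mathcal M$.

Put $\Lambda:=\sqrt a/\sigma$. Take a smooth function $\varphi:\R^3\to[1,\Lambda]$ with
\[
\varphi=1\text{ on }\Gamma,\qquad\varphi=\Lambda\text{ on }\{\dist(\cdot,\Gamma)\ge\sigma\},\qquad|\nabla^k\varphi|\le C_k\Lambda\sigma^{-k}.
\]
Give $\mathcal M$ a metric which is at least $\varphi^2dx^2$, equals $\varphi^2dx^2$ on $\{\dist(\cdot,\Gamma)\le4\sigma\}$, and makes $\partial\mathcal M$ strictly convex. To obtain it, take any metric near $\partial\mathcal M$ with strictly convex boundary, multiply it by a large constant, and use a partition of unity. The theorem of Meeks and Yau gives an embedded nontrivial sphere $\Sigma$ of least area. Its area in this metric is at most $a$.

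If $\Sigma$ did not separate the connected sets $\operatorname{int}N_\pm$, it would bound a ball in $\mathcal M$ by Alexander's theorem. So $\Sigma$ separates $X_-$ from $X_+$. In particular it encloses $B_1$, and its Euclidean area is at least $4\pi$. Since $4\pi\Lambda^2>a$, it meets $\{\dist(\cdot,\Gamma)<\sigma\}$. If it contained a point at distance $2\sigma$ from $\Gamma$, the monotonicity formula in the ball of radius $\sigma$ about that point would give area at least $\pi\Lambda^2\sigma^2>a$. Hence $\Sigma\subset\{\dist(\cdot,\Gamma)<2\sigma\}$, and i) follows.

Let $\ell:=c\sigma/\Lambda$ with $c$ small. For every $x_0$, the function $\varphi(x_0+\ell\,\cdot)/\varphi(x_0)$ is close to $1$ in $C^{10}(B_1)$. Since $\Sigma$ is two-sided and stable, Schoen's estimate and elliptic regularity for minimal graphs give the curvature bounds in ii). The Euclidean area of $\ell^{-1}\Sigma$ is at most $a/\ell^2$, which is bounded by a constant times a power of $j$.
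\end{proof}

We call a positive number \emph{controlled} if it lies between $\exp(-Cj^N)$ and $\exp(Cj^N)$. A local diffeomorphism is \emph{controlled} on a set if its first two derivatives, and those of its local inverse, are bounded there by $\exp(Cj^N)$. On spheres we use the round metric. Compositions of a bounded number of controlled maps are controlled.

\begin{lemma}\label{collar}{\bf (Collar).}
There are a controlled number $\tau\le\sigma$ and a controlled diffeomorphism $e$ from $\Sp^2\times[-1,1]$ onto $\{\dist(\cdot,\Sigma)\le\tau\}$ such that $e(\omega,t)$ has signed distance $t\tau$ from $\Sigma$, negative inside.
\end{lemma}

\begin{proof}
We work with the rescaled surface $\ell^{-1}\Sigma$, still denoted by $\Sigma$. By the curvature and area bounds, its intrinsic diameter is at most $Cj^N$.

Let $\mathbf n$ be either unit normal field, and let $b(x):=\inf\{t>0:x+t\mathbf n(x)\in\Sigma\}\in(0,\infty]$. Suppose that $b(x)$ is smaller than a small constant $b_0<1$. The sheets of $\Sigma$ through $x$ and through $x+b(x)\mathbf n(x)$ are disjoint and have bounded curvature. So they are graphs over a common disc of fixed radius in $T_x\Sigma$. The difference of these two minimal graphs is a positive solution of a linear uniformly elliptic equation with bounded coefficients. Harnack's inequality gives $b\le Cb(x)$ on an intrinsic ball of fixed radius about $x$.

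By iteration, if $b\le\exp(-Cj^N)$ at one point, with $C$ large, then $b<b_0$ everywhere. This is impossible. Indeed, on the side of $\mathbf n$ there is a point at distance at least $1$ from $\Sigma$, and $b\ge1$ at its nearest point on $\Sigma$. Thus $b\ge\exp(-Cj^N)$ for both normal fields. The normal injectivity radius is the smaller of the focal distance and half the length of the shortest doubly normal chord. It is therefore at least $\exp(-Cj^N)$.

It remains to find a controlled diffeomorphism from $\Sigma$ to $\Sp^2$. By the curvature bounds, each point is the centre of an isothermal chart of fixed small size with uniform $C^3$ bounds. Choose $P_0,P_\infty\in\Sigma$ at distance at least one, and disjoint discs $\Delta_0,\Delta_\infty$ of fixed radius about them. Uniformization gives a conformal diffeomorphism $F:\Sigma\to\mathbb C\cup\{\infty\}$ with $F(P_0)=0$, $|dF(P_0)|=1$ and $F(P_\infty)=\infty$.

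Koebe's distortion theorem gives $|\nabla\log|dF||\le C$ on $\Sigma\setminus\Delta_\infty$. So $|dF|$ is controlled and $|F|\le\exp(Cj^N)$ on this set. By the one-quarter theorem, $|F|\ge c$ outside $\Delta_0$. Hence $|d(1/F)|$ is controlled outside both discs, and the distortion theorem for $1/F$ extends this to $\Sigma\setminus\Delta_0$. Cauchy's estimates bound the second derivatives. So $F$ is controlled, and we obtain $e$ from $F^{-1}$ and the normal exponential map.
\end{proof}

The next proof is Brown's argument \cite{Br} with bounds. For a quantitative Schoenflies theorem in the quasiconformal setting, see \cite{Ge}.

\begin{lemma}\label{contract}{\bf (Contraction).}
Assume \eqref{hyp} and let $\lambda_j:=\frac14\exp(-j^N)$. There is a controlled diffeomorphism $S_j$ of $\R^3$ such that $S_j=\lambda_j\id$ on $X_-$ and $S_j=\id$ on $X_+$.
\end{lemma}

\begin{proof}
The complement in $\Sp^3$ of the open collar $\mathcal C:=e(\Sp^2\times(-1,1))$ has two components $Y_-\supset X_-$ and $Y_+\supset X_+$. Define $q:\mathcal C\to B_1\setminus\{0\}$ by $q(e(\omega,t)):=\frac{1+t}2\omega$. Let $P$ be a point of $\Sigma$ farthest from the origin. By Lemma \ref{sphere} i), $X_-\subset B_{|P|-\sigma}$.

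Since $|q(P)|=\frac12$, there is a diffeomorphism $\varkappa$ of $B_1$, with uniform bounds, which is the identity near $\partial B_1$ and exchanges $0$ and $q(P)$. Set
\[
Q:=q^{-1}\circ\varkappa\circ q\ \text{ on }\mathcal C\setminus\{P\},\qquad Q:=\id\ \text{ on }Y_+ .
\]
This is a diffeomorphism of $\Sp^3\setminus(Y_-\cup\{P\})$, and $Q(x)\to P$ as $x\to Y_-$. The maps $Q^{\pm1}$ are controlled wherever $q$ stays at a controlled distance from $0$ and from $q(P)$.

Let $H$ be a controlled diffeomorphism of $\Sp^3$ which is the identity on $B_{c\tau}(P)$ and maps $\Sp^3\setminus B_1$ into $B_{\tau/2}(P)$. It can be taken radial in M\"obius coordinates which send $P$ to $0$ and $0$ to $\infty$. Define
\[
\Theta:=Q^{-1}\circ H\circ Q\ \text{ on }\Sp^3\setminus(Y_-\cup\{P\}),\qquad\Theta:=\id\ \text{ on }Y_- .
\]
The first formula takes values in $\mathcal C$, because $B_1\subset Y_-$. It gives the identity near $Y_-$. So $\Theta$ is a smooth embedding of $\Sp^3\setminus\{P\}$ into $\Sp^3\setminus Y_+$.

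We claim that $\Theta$ is controlled on $B_{|P|-\sigma/2}$. Let $x\notin Y_-$ lie in this ball, so that $|x-P|\ge\sigma/2$. If $Q(x)\in B_{c\tau}(P)$, then $\Theta=\id$ near $x$. Otherwise, either $x\in Y_+$, or $q(x)$ stays at a controlled distance from $0$ and from $q(P)$. In both cases $Q$ is controlled at $x$. Moreover, $H(Q(x))$ lies in $B_{\tau/2}(P)\setminus B_{c\tau}(P)$, where $Q^{-1}$ is controlled. This proves the claim.

Let $T$ be a controlled radial diffeomorphism which is compactly supported in $B_{|P|-\sigma/2}$ and equals $\lambda_j\id$ on $B_{|P|-\sigma}$. Let $S_j:=\Theta\circ T\circ\Theta^{-1}$ on the image of $\Theta$, and $S_j:=\id$ elsewhere. Then $S_j=\id$ on $Y_+$. Both $X_-$ and $\lambda_jX_-\subset B_1$ lie in $Y_-$, where $\Theta=\id$. Hence $S_j=\lambda_j\id$ on $X_-$.
\end{proof}

\section{Filling a hole}

We first fill the hole of $Z$ at bounded cost, and then reduce the cost. In each lemma, the second assertion is needed only in the incompressible case.

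\begin{lemma}\label{rough}{\bf (Filling at bounded cost).}
Assume \eqref{hyp}. There is an orientation preserving map $\z$ on $B_8$ such that
\[
\z=\w\ \text{ for }|x|\ge4,\qquad\z(B_4)\subset B_5,\qquad\int_{B_8}\G(\nabla\z)\,dx\le C .
\]
If in addition $\|\w-\id\|_{L^\infty(Z)}\le\delta$ and $\|\det\nabla\w-1\|_{C^{0,\alpha}(Z)}\le\delta$, with $\delta$ below a fixed threshold, then $\z$ can be chosen so that $\|\det\nabla\z-1\|_{C^{0,\alpha}(B_8)}\le C\delta$.
\end{lemma}

\begin{proof}
\textbf{Step 1: collapsing $K(2)$.} Let $r_0:=1$ and $r_j:=\lambda_1\cdots\lambda_j$. Define
\[
S:=\id\ \text{ outside }K(s_1),\qquad S:=r_{j-1}S_j\ \text{ on }K(s_j)\setminus K(s_{j+1}).
\]
Near $\partial K(s_j)$, the two adjacent formulas both give $r_{j-1}\id$. Since $S_j$ preserves $K(s_j)$, the image of the $j$-th layer is
\[
L_j:=r_{j-1}K(s_j)\setminus r_jK(s_{j+1})\subset\{r_j\le|x|\le4r_{j-1}\}.
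\]
The sets $r_{j-1}K(s_j)$ decrease to $\{0\}$. So $S$ is a diffeomorphism from $\R^3\setminus K(2)$ onto $\R^3\setminus\{0\}$.

Let $T_j$ be a controlled radial diffeomorphism which equals $\lambda_j\id$ near $\overline B_{s_{j+1}}$ and is compactly supported in $B_{s_j}$. From these maps we build, in the same way, a radial diffeomorphism $T:\R^3\setminus\overline B_2\to\R^3\setminus\{0\}$. Set $\z_0:=T\circ\w\circ S^{-1}$ and $\z_0(0):=0$. Then $\z_0$ is continuous, $\z_0=\w$ for $|x|\ge\frac72$, $\z_0(B_4)\subset B_5$, and
\[
\z_0(x)=r_{j-1}\,(T_j\circ\w\circ S_j^{-1})(x/r_{j-1})\qquad\text{for }x\in L_j .
\]
The decisive fact is that $r_{j-1}\le\exp(-cj^{N+1})$ for $j\ge2$, whereas all distortions are at most $\exp(Cj^N)$. By \eqref{Gm} and a change of variables,
\begin{equation}\label{weighted}
\int_{B_8}|x|^{-2}\G(\nabla\z_0)\,dx\le C+\sum_{j\ge1}r_{j-1}^3\,r_j^{-2}\exp(Cj^N)\int_Z\G(\nabla\w)\,dx\le C .
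\end{equation}
So $\z_0\in W^{1,p}(B_8)$, and the first assertion holds with $\z=\z_0$.

\textbf{Step 2: a H\"older continuous Jacobian.} Assume the additional hypothesis and let $J_0:=\det\nabla\z_0$. For every $\eta>0$, a controlled number is at most $C_\eta|x|^{-\eta}$ on $L_j$. If $x\in L_j$, the ball $B_{|x|/2}(x)$ meets only layers $L_i$ with $|i-j|\le C$. Moreover, $\det\nabla T$ is a radial function, and $\w$ and $\det\nabla\w$ are bounded in $C^{0,\alpha}$. The chain rule therefore gives
\[
J_0(x)^{\pm1}\le C_\eta|x|^{-\eta},\qquad|J_0(x)-J_0(x')|\le C_\eta|x|^{-\eta-\alpha}|x-x'|^\alpha\quad\text{if }|x-x'|\le|x|/2 .
\]
Let $\kappa:=1/(8m)$. For $0<|x|\le1$, let $J_1(x)$ be the mollification of $J_0$ at $x$ at scale $\frac12|x|^{1+\kappa}$. Then
\begin{equation}\label{J1}
J_1^{\pm1}\le C_\eta|x|^{-\eta},\qquad|\nabla J_1|\le C_\eta|x|^{-1-\kappa-\eta},\qquad|J_0/J_1-1|\le C_\eta|x|^{\alpha\kappa-\eta}.
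\end{equation}
Thus $J_0/J_1$ tends to $1$ at the origin at a power rate, while its local $C^{0,\alpha}$ seminorms grow at most like a power of $1/|x|$. Hence it is H\"older continuous on $B_1$ and bounded away from zero, with uniform exponent and constants.

Take a smooth function $\zeta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and has support in $[0,1)$. Take a nonnegative $b\in C_c^\infty(\frac12,1)$ with $\int b(r)r^2dr=1$. In polar coordinates, set
\[
J_2(r\omega):=\vartheta\zeta(r)J_1(r\omega)+1-\zeta(r)+b(r)\int_0^1\zeta(s)\big(1-\vartheta J_1(s\omega)\big)s^2\,ds .
\]
By \eqref{J1} we can fix $\vartheta>0$ so that the last integral is positive. Then $J_2$ satisfies the first two bounds in \eqref{J1}. The quotient $J_0/J_2$ is H\"older continuous and bounded away from zero on $B_8$, again uniformly. Also, $\int_0^1J_2(s\omega)s^2ds=\frac13$ for every $\omega$. Define
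\[
\psi(r\omega):=\rho(r,\omega)\,\omega,\qquad\rho(r,\omega)^3:=3\int_0^rJ_2(s\omega)s^2\,ds .
\]
This homeomorphism is the identity outside $B_1$. Away from $0$ it is a $C^1$ diffeomorphism with $\det\nabla\psi=J_2$. In a polar frame $\nabla\psi$ is triangular, with diagonal entries $J_2r^2/\rho^2$, $\rho/r$, $\rho/r$ and off-diagonal part $\nabla_\omega\rho/r$. By \eqref{J1},
\[
(\rho/r)^{\pm1}\le C_\eta r^{-\eta},\qquad\dis{\nabla\psi}\le Cr^{-2\kappa}.
\]
In particular $|\nabla\psi^{-1}(y)|\le C|y|^{-4\kappa}$, so $\psi^{-1}$ is H\"older continuous.

Let $\z_1:=\z_0\circ\psi^{-1}$. By \eqref{Gm} and \eqref{weighted},
\[
\int_{B_8}\G(\nabla\z_1)\,dx\le C\int_{B_8}|x|^{-2\kappa m}J_2\,\G(\nabla\z_0)\,dx\le C .
\]
The Jacobian $J:=\det\nabla\z_1=(J_0/J_2)\circ\psi^{-1}$ is H\"older continuous and bounded away from zero, with uniform exponent and constants.

\textbf{Step 3: a Jacobian close to one.} The degree of $\z_1$ on $B_4$ is one on $B_{4-\delta}$ and zero outside $\overline B_{4+\delta}$. In between it is a.e.\ zero or one, because the degree on $B_7$ is one there. Hence $\int_{B_4}J\,dx=|B_4|+O(\delta)$. Cut off $\det\nabla\w-1$ inside $B_4$ and add a multiple of a fixed bump function. This gives a function $J'$ on $B_8$ with
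\[
J'=\det\nabla\w\ \text{ for }|x|\ge4,\qquad\|J'-1\|_{C^{0,\alpha}(B_8)}\le C\delta,\qquad\int_{B_4}J'\,dx=\int_{B_4}J\,dx .
\]
For small $\delta$ we have $J'\ge\frac12$. Take $\chi$ from \eqref{DM} on $B_4$ and extend it by the identity. By \eqref{Gm}, the map $\z:=\z_1\circ\chi$ has all the required properties.
\end{proof}

We now shrink the filling. Shrinking a costly region is a familiar device in the approximation of Sobolev maps, see \cite{BPV}. Here it must be done in the domain and in the target at once.

\begin{lemma}\label{fill}{\bf (Filling at small cost).}
There are $\eps_1>0$ and $\beta\in(0,\alpha)$ with the following property. Assume \eqref{hyp}, and let $|\w-\id|\le\eps^{1/p}$ with $0<\eps\le\eps_1$. Then there is an orientation preserving map $\widehat\w:B_8\to B_9$ with $\widehat\w=\w$ for $|x|\ge7$ and
\begin{equation}\label{fill1}
\int_{B_8}\V(\nabla\widehat\w)\,dx\le C\int_Z\big(\V(\nabla\w)+|\w-\id|^2\big)\,dx+C\eps^3 .
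\end{equation}
If in addition $\|\det\nabla\w-1\|_{C^{0,\alpha}(Z)}\le\eps^{1/p}$, we can also require that
\begin{equation}\label{fill2}
\begin{gathered}
\|\det\nabla\widehat\w-1\|_{C^{0,\beta}(B_8)}\le C\eps^\beta,\\
\int_{B_8}|\det\nabla\widehat\w-1|^2\,dx\le C\int_Z\big(|\det\nabla\w-1|^2+|\w-\id|^2\big)\,dx+C\eps^3 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\z$ be given by Lemma \ref{rough}. Fix an integer $M\ge\max\{4p,2m+5\}$, and a smooth nondecreasing function $\zeta$ which vanishes on $[0,5]$ and equals $1$ on $[6,\infty)$. Put
\[
\lambda(x):=\eps+(1-\eps)\zeta(|x|)^M,\qquad R(x):=\lambda(x)x,\qquad\widehat\w:=R\circ\z\circ R^{-1}.
\]
For $|x|<4$ we have $\widehat\w(\eps x)=\eps\z(x)$. So $R(B_4)$ contributes at most $C\eps^3$ to the integrals in \eqref{fill1} and \eqref{fill2}.

Let $k:=\lambda^{-1/M}\in[1,\eps^{-1/M}]$. Since $\lambda\ge\zeta^M$, we have $|\nabla^i\lambda|\le C\lambda k^i$ for $i\le3$. Hence $\nabla R$ is symmetric with eigenvalues $\lambda$, $\lambda$ and a third one in $[\lambda,C\lambda k]$, and $|\nabla^2R|\le C\lambda k^2$. Moreover, $1/k$ is uniformly Lipschitz and $k|\w-\id|\le\eps^{1/p-1/M}$ is small. So $\lambda$ is comparable with $\lambda(x)$ on the segment from $x$ to $\w(x)$.

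For $|x|>4$ we thus have $\nabla\widehat\w(R(x))=\A\nabla\w(x)\B$, where
\[
\A:=\frac{\nabla R(\w(x))}{\lambda(x)},\quad\B:=\lambda(x)\nabla R(x)^{-1},\quad\dis\A+\dis\B\le Ck,\quad|\A\B-\I|\le Ck^2|\w-\id| .
\]
By \eqref{Vm}, at these points
\[
\V(\nabla\widehat\w\circ R)\det\nabla R\le C\lambda^3k^{2m+5}\big(\V(\nabla\w)+|\w-\id|^2\big).
\]
Since $\lambda^3k^{2m+5}\le1$, this proves \eqref{fill1}.

Under the additional hypothesis, for $|x|>4$,
\[
|\det\nabla\widehat\w\circ R-1|\le C\big(|\det\nabla\w-1|+k^2|\w-\id|\big)\le C\eps^{1/(2p)} .
\]
This gives the integral bound in \eqref{fill2}. With Lemma \ref{rough}, it also gives $|\det\nabla\widehat\w-1|\le C\eps^{1/(2p)}$ on all of $B_8$. Finally, $\det(\A\B)=1$ near $\partial B_4$, and $R^{-1}$ is $\eps^{-1}$-Lipschitz. So $\|\det\nabla\widehat\w\|_{C^{0,\alpha}(B_8)}\le C\eps^{-C}$. Interpolation between the last two bounds gives the H\"older estimate for a small $\beta$.
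\end{proof}

\section{Cut-off}

Two more lemmas are needed. The first provides an immersion of a punctured half-space which has bounded displacement and expands by a factor of order $1/x_3$. Let
\[
\mathcal P:=\big(\mathbb Z^2\times\{\tfrac32\}\big)\cup\bigcup_{n\ge0}2^{-n}\big(\mathbb Z^2\times\{\tfrac34\}\big).
\]

\begin{lemma}\label{imm}{\bf (Expanding immersion).}
Let $c_0\in(0,\frac1{10})$. There is a smooth map $\phi_0:\{x_3>0\}\setminus\mathcal P\to\R^3$ such that $\phi_0-\id$ is $\mathbb Z^2$-periodic and vanishes for $x_3\ge2$, and
\[
\det\nabla\phi_0>0,\qquad|\phi_0-\id|+\dis{x_3\nabla\phi_0}+x_3^2|\nabla^2\phi_0|+x_3^3|\nabla^3\phi_0|\le C(c_0)
\]
at all points with $0<x_3\le4$ and $\dist(x,\mathcal P)\ge c_0x_3$.
\end{lemma}

\begin{proof}
We apply the $h$-principle three times. First, there is an immersion $\iota_0:\TT\times\R\to\R^3$ whose gradient is null-homotopic in $GL_+(3)$. The same is then true of $x\mapsto\iota_0(2x)$.

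Second, as both gradients are null-homotopic, there is an immersion of $(\TT\times\R)\setminus\{(0,0,\frac34)\}$ which equals $\iota_0(x)$ near $\{x_3\ge1\}$ and $\iota_0(2x)$ near $\{x_3\le\frac12\}$. The puncture provides the path required by the $h$-principle. Let $\iota$ be the restriction of this immersion to $\{x_3\ge\frac12\}$, extended by the rule $\iota(x)=\iota(2x)$ for $0<x_3\le\frac12$. The extension is smooth off $\mathcal P$.

Consider the points with $x_3\le1$ and $\dist(x,\mathcal P)\ge c_0x_3$. A suitable power of $2$ sends each of them into a fixed compact subset of the punctured slab $\TT\times[\frac12,1]$. So at these points $|\iota|+\dis{x_3\nabla\iota}+x_3^2|\nabla^2\iota|+x_3^3|\nabla^3\iota|\le C$. Multiplying $\iota$ by a large constant, we may also assume $|(\nabla\iota)^{-1}|\le\frac12$ there. Then $\phi_0:=\id+\iota$ satisfies the required bounds for $x_3\le1$.

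Third, near $\{x_3=1\}$ the matrices $s\I+\nabla\iota$, $0\le s\le1$, are invertible. So $\I+\nabla\iota$ is null-homotopic there. Apply the $h$-principle to a neighbourhood of $\TT\times[1,2]$, punctured at $(0,0,\frac32)$, with target $\TT\times\R$. Start from the map $\id+\zeta(x_3)\iota$, where $\zeta=1$ near $1$ and $\zeta=0$ near $2$. We get an immersion which equals $\id+\iota$ near $\{x_3=1\}$ and $\id$ near $\{x_3=2\}$. Lifting the relative homotopy to $\R^3$ shows that it is the sum of $\id$ and a periodic map, with the same values near these two planes. This defines $\phi_0$ for $1\le x_3\le2$, where the bounds follow by compactness.
\end{proof}

The second lemma corrects Jacobians that oscillate at all scales near the boundary. Its proof combines the fixed point argument of \cite{DM} with the decomposition technique of \cite{DRS}. For a bounded smooth connected open set $D$, let $\delta(x):=\dist(x,\partial D)$ and
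\[
\|g\|_*:=\sup_D|g|+\sup_{x\in D}\delta(x)^\beta[g]_{C^{0,\beta}(B_{\delta(x)/2}(x))} .
\]

\begin{lemma}\label{jac}{\bf (Volume correction).}
There are $c,C>0$, depending on $D$ and $\beta$, with the following property. If $\|g\|_*\le c$ and $\int_Dg\,dx=0$, there is a bi-Lipschitz map $\psi$ of $\overline D$ onto itself, with $\psi=\id$ on $\partial D$, such that
\[
\det\nabla\psi=1+g,\qquad|\nabla\psi-\I|\le\tfrac12,\qquad\|\nabla\psi-\I\|_{L^2}\le C\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Choose points $x_i\in D$ which form a net with local spacing a small fixed multiple of $\delta$. The balls $B^i:=B_{\delta(x_i)/2}(x_i)$ have bounded overlap. Let $(\zeta_i)$ be a partition of unity subordinate to them, with scale-invariant bounds.

We arrange the balls in a rooted tree. Take a finite family with connected union which contains all the balls that are not close to $\partial D$, and choose a spanning tree of its intersection graph. For any other $i$, move along the inner normal to find a parent $i'$ with $|x_{i'}-x_i|\le\delta(x_i)/4$ and $\delta(x_{i'})\ge\frac98\delta(x_i)$. Then all descendants of $B^i$ lie in the dilated ball $CB^i$, and the number of children of a ball is bounded. Let $b_i$ be a bump function of integral one at scale $\delta(x_i)$, supported in the intersection of $B^i$ with its parent.

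Given $g$ with zero mean, let $m_i$ be the sum of $\int\zeta_lg\,dx$ over $l=i$ and all descendants $l$ of $i$. It vanishes at the root. Set
\[
g_i:=\zeta_ig-m_ib_i+\sum_{l\text{ child of }i}m_lb_l .
\]
Then $g_i$ has zero mean and compact support in $B^i$, and $\sum_ig_i=g$. Since $|m_i|\le\int_{CB^i\cap D}|g|\,dx$, the scale-invariant $C^{0,\beta}$ norm of $g_i$ is at most $C\|g\|_*$. For the same reason, $|g_i|$ is bounded by a multiple of the maximal function of $g$. Apply the Bogovski\u\i\ operator of $B^i$ to $g_i$ and sum over $i$. We obtain a Lipschitz field $\mathcal Bg$, linear in $g$ and vanishing on $\partial D$, with
\[
\dv\mathcal Bg=g,\qquad\|\nabla\mathcal Bg\|_*\le C\|g\|_*,\qquad\|\nabla\mathcal Bg\|_{L^2}\le C\|g\|_{L^2}.
\]

The polynomial $\mathcal N(\A):=\det(\I+\A)-1-\Tr\A$ has only quadratic and cubic terms. Moreover, $\int_D\mathcal N(\nabla\uu)\,dx=0$ for Lipschitz fields $\uu$ vanishing on $\partial D$. The norm $\|\cdot\|_*$ is submultiplicative. So, if $c$ is small, $\uu\mapsto\mathcal B(g-\mathcal N(\nabla\uu))$ is a contraction on the set of such fields with $\|\nabla\uu\|_*\le2C\|g\|_*$. Its fixed point satisfies $\det(\I+\nabla\uu)=1+g$ and
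\[
\|\nabla\uu\|_{L^2}\le C\|g\|_{L^2}+C\|\nabla\uu\|_{L^\infty}\|\nabla\uu\|_{L^2}.
\]
The last term can be absorbed. Extend $\uu$ by zero. Then $\psi:=\id+\uu$ is a bi-Lipschitz map of $\R^3$ which fixes the complement of $D$.
\end{proof}

We cut along tori, because a thin layer around a torus has a periodic structure. Let $B:=B_{1/2}$. Fix a smooth embedding $\Psi:\TT\times[-1,1]\to B$ such that the surfaces $\Psi(\TT\times\{a\})$ bound open solid tori $U_a$ which increase with $a$. We require that $U_{-1}$ contain a ball $B_{\theta_0}$.

\begin{theorem}\label{cutoff}{\bf (Cut-off).}
Assume \eqref{W1} and \eqref{W2}. There is $C_*\ge3$, depending only on $\W$, with the following property. Let $|a|\le\frac12$, let $1/t$ be a sufficiently large integer, and put
\[
D^+:=U_{a+3t}\setminus\overline U_a,\qquad D^-:=U_a\setminus\overline U_{a-3t},\qquad D^*:=\overline U_{a+C_*t}\setminus U_{a-C_*t}.
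\]
Let $\eps_k\to0^+$, and let $\w_k$ be admissible maps on $B$ with
\begin{equation}\label{small}
\int_B\V(\nabla\w_k)\,dx=O(\eps_k^2),\qquad\|\w_k-\id\|_{L^2(B)}=o(\eps_k).
\end{equation}
Then for large $k$ there are admissible maps $\z_k^\pm$ on $B$ such that
\[
\z_k^+=\id\text{ in }U_a,\quad\z_k^+=\w_k\text{ outside }U_{a+3t},\qquad\z_k^-=\w_k\text{ in }U_{a-3t},\quad\z_k^-=\id\text{ outside }U_a,
\]
and, as $k\to\infty$ with $t$ fixed,
\begin{equation}\label{cost}
\int_{D^\pm}\V(\nabla\z_k^\pm)\,dx\le C_*\int_{D^*}\V(\nabla\w_k)\,dx+o(\eps_k^2).
\end{equation}
\end{theorem}

\begin{proof}
Fix a sign, write $D=D^\pm$, drop the index $k$, and put $\uu:=\w-\id$. Constants denoted by $C$ are independent of $a$, $t$ and the sequence, while $C_t$ may depend on them. By \eqref{V0} and Morrey's inequality, $\|\uu\|_{C^{0,\alpha}(B)}\le C_t\eps^{2/p}$.

\textbf{Step 1: the immersion.} The map $\Psi_t(x):=\Psi(tx_1,tx_2,a\pm tx_3)$ is a covering of $D$ by $\R^2\times(0,3)$. Define $d(\Psi_t(x)):=tx_3$. This function is comparable with the distance from $\partial U_a$. Let $x_i$ be the points of $\Psi_t(\mathcal P)$, and let $r_i:=c_1d(x_i)$. We fix $c_1$, depending only on $\Psi$, so that the balls $B_{9r_i}(x_i)$ are disjoint and lie in $\{0<d<2t\}$, and $d$ is comparable with $r_i$ on them.

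Take $\phi_0$ from Lemma \ref{imm}, with $c_0$ small compared with $c_1$. By periodicity, $\phi:=\Psi_t\circ\phi_0\circ\Psi_t^{-1}$ is well defined on $\{0<d<4t\}$ outside the balls $B_{r_i/4}(x_i)$. There it has positive Jacobian, it equals $\id$ for $d\ge2t$, and
\begin{equation}\label{phi}
|\phi-\id|\le Ct,\qquad\dis{\tfrac dt\nabla\phi}+\tfrac{d^2}t|\nabla^2\phi|+\tfrac{d^3}t|\nabla^3\phi|\le C .
\end{equation}
Let $D':=D\setminus\bigcup_i\overline B_{r_i/2}(x_i)$. For $x\in D'$ let $Q_x:=B_{c_2d(x)}(x)$, with $c_2$ small and fixed. By \eqref{phi}, $\phi$ is a diffeomorphism from $Q_x$ onto a set which contains $B_{ct}(\phi(x))$. This set lies in $D^*$ if $C_*$ is large.

For every Borel function $\zeta\ge0$ we claim that
\begin{equation}\label{sum}
\int_{D'}\zeta\circ\phi\,dx\le C\int_{D^*}\zeta\,dx .
\end{equation}
Indeed, cover the part of $D'$ where $2^{-n-1}\le d/(3t)\le2^{-n}$ by balls $Q_x$ with bounded overlap. Each ball contributes at most $C8^{-n}\int_{\phi(Q_x)}\zeta\,dx$. Since $|\phi-\id|\le Ct$, a given point lies in at most $C4^n$ of the sets $\phi(Q_x)$. Summing over $n\ge0$ gives \eqref{sum}.

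\textbf{Step 2: pulling back.} For large $k$ we have $\|\uu\|_{L^\infty}\ll t$, so we may define
\[
\z(x):=(\phi|_{Q_x})^{-1}\big(\w(\phi(x))\big),\qquad x\in D' .
\]
By local injectivity of $\phi$, we have $\z=(\phi|_{Q_x})^{-1}\circ\w\circ\phi$ on $D'\cap\frac12Q_x$. So $\z$ is locally orientation preserving, and $\z=\w$ for $d\ge\frac52t$. Moreover, $\nabla\z=\A\,(\nabla\w\circ\phi)\,\B$ with $\A:=\frac td\nabla\phi(\z)^{-1}$ and $\B:=\frac dt\nabla\phi$. By \eqref{phi},
\begin{equation}\label{pull}
\dis\A+\dis\B\le C,\qquad\frac{|\z-\id|}d+|\A\B-\I|\le C\,\frac{|\uu\circ\phi|}t .
\end{equation}
Hence \eqref{Vm}, \eqref{sum} and \eqref{small} give
\begin{equation}\label{pull2}
\int_{D'}\V(\nabla\z)\,dx\le C\int_{D^*}\V(\nabla\w)\,dx+o(\eps^2),\qquad\int_{D'}\frac{|\z-\id|^2}{d^2}\,dx=o(\eps^2).
\end{equation}
In the incompressible case, $\det\nabla\z=\det(\A\B)=\det\nabla\phi/\det\nabla\phi(\z)$. So $\|\det\nabla\z-1\|_{L^2(D')}=o(\eps)$. By \eqref{phi}, the $C^{0,\alpha}$ norm of $\det\nabla\z-1$ on $D'\cap\frac12Q_x$, rescaled to unit size, is at most $C_t\eps^{2/p}$.

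\textbf{Step 3: filling the holes.} On $Z$ consider the maps $\w^i(x):=(\z(x_i+r_ix)-x_i)/r_i$. Each shell $x_i+r_iZ$ is covered by a bounded number of balls $\frac12Q_x$. Therefore, uniformly in $i$,
\[
|\w^i-\id|\le C_t\eps^{2/p},\qquad\int_Z\V(\nabla\w^i)\,dx\le C_t\eps^2 .
\]
In the incompressible case we also have $\|\det\nabla\w^i-1\|_{C^{0,\alpha}(Z)}\le C_t\eps^{2/p}$. So, for large $k$, Lemma \ref{fill} applies to all the $\w^i$ at once. Redefine $\z$ on $B_{8r_i}(x_i)$ by $\z(x_i+r_ix):=x_i+r_i\widehat{\w^i}(x)$.

Now $\z$ is defined on $D$, and $|\z-\id|\le Cd$. Multiply \eqref{fill1} by $r_i^3$ and sum over $i$. Using \eqref{pull2} and $\sum_ir_i^3\le C$, we get
\[
\int_D\V(\nabla\z)\,dx\le C\int_{D^*}\V(\nabla\w)\,dx+o(\eps^2).
\]
In particular $\z\in W^{1,p}(D)$, with trace $\id$ on $\partial U_a$ and trace $\w$ on the other face of $D$. Extend $\z$ to $B$ by $\id$ and by $\w$ as in the statement. This ends the proof in the compressible case.

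\textbf{Step 4: incompressibility.} Let $g:=\det\nabla\z-1$ on $D$. By Step 2 and \eqref{fill2}, we have $\|g\|_*\to0$ and $\|g\|_{L^2(D)}=o(\eps)$. Near $\partial B$ the map $\z$ agrees with $\w$ or with $\id$, so $\int_B\det\nabla\z\,dx=|B|$. Since $\det\nabla\z=1$ outside $D$, it follows that $\int_Dg\,dx=0$. Take $\psi$ from Lemma \ref{jac}. The map $\z\circ\psi^{-1}$ has Jacobian one, and \eqref{Vm} gives
\[
\int_D\V(\nabla(\z\circ\psi^{-1}))\,dx\le C\int_D\V(\nabla\z)\,dx+C_t\|g\|_{L^2(D)}^2 .
\]
So this map satisfies \eqref{cost}.
\end{proof}

\section{Regularity of minimizers}

We can now run a blow-up argument in the manner of \cite{Ev,EG87}. As in \cite{MP}, solutions of the linearized problem are turned into admissible deformations by taking their flows.

\begin{lemma}\label{decay}{\bf (Excess decay).}
Assume \eqref{W1}, \eqref{W2}, \eqref{W3}, and let $\K\subset\GG$ be compact. There is $C_1>0$ such that for every $\theta\in(0,\theta_0)$ there is $\eps_0>0$ with the following property. Let $\y$ be a local minimizer, and let $B_r(x_0)\subset\subset\Omega$, $\F\in\K$ and $0<\eps\le\eps_0$. If
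\[
E(x_0,r,\F)\le\eps^2\qquad\text{and}\qquad r\|\f\|_{L^\infty}\le\eps_0\eps,
\]
then there is $\F'\in\GG$ with $|\F'-\F|\le C_1\eps$ and $E(x_0,\theta r,\F')\le C_1\theta^2\eps^2$.
\end{lemma}

\begin{proof}
The constant $C_1$ is fixed at the end. Suppose that the claim fails for some $\theta$ and for $\eps_0=1/k$, $k\in\mathbb N$, with matrices $\F_k\in\K$ and numbers $\eps_k\to0$. Rescale the balls to $B_1$, multiply the deformations by $\F_k^{-1}$, and subtract constants. We obtain maps $\y_k$ on $B_1$ which are local minimizers for the densities $\W_k:=\W(\F_k\,\cdot)$ and for forces $\f_k$, with
\[
\int_{B_1}\V(\nabla\y_k)\,dx\le|B_1|\eps_k^2,\qquad\|\f_k\|_{L^\infty}=o(\eps_k),\qquad\int_{B_1}(\y_k-\id)\,dx=0 .
\]
By \eqref{V0}, $\y_k\to\id$ uniformly. Along a subsequence, $\F_k$ converges and $\uu_k:=(\y_k-\id)/\eps_k\rightharpoonup\uu$ in $H^1(B_1)$, with $\|\nabla\uu\|_{L^2}\le C$. On $SL(3)$ we have $|\Tr(\F-\I)|\le C\V(\F)$. So in both cases $\nabla\uu\in\LL$ a.e.

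\textbf{Step 1: the linearized equation.} Define
\[
\mathbf P_k(\F):=D\W_k(\F)\F^T-D\W_k(\I)\det\F,\qquad\mathbf L_k:=D\mathbf P_k(\I),\qquad\mathbf L:=\lim_k\mathbf L_k .
\]
Using Taylor's formula near $\I$, and \eqref{W2} and \eqref{Gm} away from $\I$, we get
\begin{equation}\label{stress}
\big|\big(\mathbf P_k(\F)-\mathbf L_k(\F-\I)\big):\A\big|\le C|\A|\,\V(\F)\qquad(\F\in\GG,\ \A\in\LL).
\end{equation}
Let $\xi\in C_c^\infty(B_1,\R^3)$ with $\nabla\xi\in\LL$, and let $\Phi^s$ be its flow. For large $k$ the map $\Phi^s\circ\y_k$ is a competitor for $\y_k$, and \eqref{W2} allows us to differentiate its energy in $s$. By \eqref{deg}, $\int\nabla\xi(\y_k)\det\nabla\y_k\,dx=0$. Therefore
\[
\int_{B_1}\mathbf P_k(\nabla\y_k):\nabla\xi(\y_k)\,dx=\int_{B_1}\f_k\cdot\xi(\y_k)\,dx=o(\eps_k).
\]
Dividing by $\eps_k$ and using \eqref{stress}, we obtain $\int\mathbf L\nabla\uu:\nabla\xi\,dx=0$. In the same way,
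\[
\frac d{ds}\int_{B_1}\W_k(\nabla\Phi^s)\,dx=\int_{B_1}\mathbf P_k(\nabla\Phi^s):\nabla\xi(\Phi^s)\,dx=s\int_{B_1}\mathbf L_k\nabla\xi:\nabla\xi\,dx+O(s^2).
\]
So \eqref{W3} gives $\int\mathbf L\nabla\xi:\nabla\xi\,dx\ge2\nu\int|\nabla\xi|^2dx$. Testing with rapidly oscillating fields, we find $\mathbf L\A:\A\ge2\nu|\A|^2$ for all $\A\in\LL$ of rank one.

Thus $\uu$ solves a system with constant coefficients which is elliptic in the sense of Douglis and Nirenberg \cite{DN}. The system is $\dv\mathbf L\nabla\uu=\nabla\pi$, $\dv\uu=0$ in the incompressible case, and $\dv\mathbf L\nabla\uu=0$ otherwise. Hence $\uu$ is smooth, and
\begin{equation}\label{ell}
\sup_{B_{3/4}}\big(|\nabla\uu|+|\nabla^2\uu|\big)\le C_2,
\end{equation}
where $C_2$ depends only on $\W$ and $\K$.

\textbf{Step 2: removing the linear part.} Choose $\widetilde\uu\in C_c^\infty(\R^3,\R^3)$ with $\nabla\widetilde\uu\in\LL$ and $\widetilde\uu=\uu$ on $B_{3/4}$. In the incompressible case this is done by cutting off a vector potential. Let $\Phi_k$ be the flow of $\widetilde\uu$ at time $\eps_k$. Then $\nabla\Phi_k\in\GG$, and $\Phi_k^{\pm1}=\id\pm\eps_k\widetilde\uu+O(\eps_k^2)$ in $C^1$. Put
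\[
\w_k:=\Phi_k^{-1}\circ\y_k\quad\text{on }B=B_{1/2}.
\]
By \eqref{Vm} and Rellich's theorem, the maps $\w_k$ satisfy \eqref{small}. In particular $(\nabla\w_k-\I)/\eps_k\rightharpoonup0$ in $L^2(B)$. We claim that
\begin{equation}\label{strong}
\int_{B_{\theta_0}}\V(\nabla\w_k)\,dx=o(\eps_k^2).
\end{equation}

Along a subsequence, the measures $\eps_k^{-2}\V(\nabla\w_k)\,dx$ converge weakly to a finite measure $\mu$ on $\overline B$. Choose $|a|\le\frac12$ with $\mu(\partial U_a)=0$. For a given $t$, let $\z_k^\pm$ be the maps of Theorem \ref{cutoff}. Put $U:=U_{a+3t}$ and $\omega(t):=\mu(D^*)+t$. Then $\omega(t)\to0$ as $t\to0$, and
\begin{equation}\label{layer}
\int_{D^*}\V(\nabla\w_k)\,dx+\int_{D^\pm}\V(\nabla\z_k^\pm)\,dx+\eps_k^2|D^\pm|\le C\omega(t)\eps_k^2+o(\eps_k^2).
\end{equation}
Here and below, $C$ does not depend on $t$. Let $\widetilde\W_k(\F):=\W_k(\F)-\W_k(\I)-D\W_k(\I):(\F-\I)$. Considering separately the cases $|\F-\I|\le\frac12$ and $|\F-\I|>\frac12$, we see that on $\GG$
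\begin{equation}\label{tilde}
|\widetilde\W_k(\F)|\le C\V(\F),\qquad c\V(\F)\le\widetilde\W_k(\F)+C|\F-\I|^2 .
\end{equation}

\textbf{Step 3: upper bound.} Define $\mathcal R_k$ by
\[
\W_k(\A\F)=\W_k(\F)+\big(\W_k(\A)-\W_k(\I)\big)\det\F+\mathcal R_k(\A,\F).
\]
The function $\mathcal R_k$ vanishes when $\A=\I$ and when $\F=\I$. Let the bilinear form $\mathfrak b_k$ be its mixed second derivative at $(\I,\I)$. For $\A,\F\in\GG$ with $|\A-\I|\le C\eps_k$,
\begin{equation}\label{rem}
|\mathcal R_k(\A,\F)-\mathfrak b_k(\A-\I,\F-\I)|\le C\big(\eps_k\V(\F)+\eps_k^2|\F-\I|\big).
\end{equation}
This follows from Taylor's formula if $|\F-\I|\le\frac12$, and from \eqref{W2} otherwise.

The map $\Phi_k\circ\z_k^+$ equals $\y_k=\Phi_k\circ\w_k$ outside $U$, so it is a competitor. We compare the two energies term by term. The load terms differ by $o(\eps_k^2)$, by Poincar\'e's inequality. By \eqref{deg}, the integral
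\[
\int_U\big(\W_k(\nabla\Phi_k(\z))-\W_k(\I)\big)\det\nabla\z\,dx
\]
has the same value for $\z=\w_k$ and for $\z=\z_k^+$. The same is true of $\int_U\nabla\z\,dx$.

Next, $(\nabla\Phi_k(\w_k)-\I)/\eps_k\to\nabla\uu$ uniformly on $B$, while $(\nabla\w_k-\I)/\eps_k\rightharpoonup0$. So \eqref{rem} gives
\[
\int_U\mathcal R_k(\nabla\Phi_k(\w_k),\nabla\w_k)\,dx=o(\eps_k^2).
\]
Finally, $\mathcal R_k(\nabla\Phi_k(\z_k^+),\nabla\z_k^+)$ vanishes in $U_a$, and on $D^+$ it is bounded by $C(\eps_k^2+\V(\nabla\z_k^+))$. Minimality, \eqref{layer} and \eqref{tilde} now yield
\begin{equation}\label{upper}
\int_U\widetilde\W_k(\nabla\w_k)\,dx\le C\omega(t)\eps_k^2+o(\eps_k^2).
\end{equation}

\textbf{Step 4: lower bound.} Extend $\z_k^-$ by the identity. By \eqref{W3},
\[
\nu\int_B|\nabla\z_k^--\I|^2\,dx\le\int_B\widetilde\W_k(\nabla\z_k^-)\,dx .
\]
Since $\z_k^-=\w_k$ on $U_{a-3t}\supset B_{\theta_0}$, this and \eqref{tilde} give
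\[
\begin{aligned}
c\int_{B_{\theta_0}}\V(\nabla\w_k)\,dx&\le\int_B\widetilde\W_k(\nabla\z_k^-)\,dx\\
&=\int_U\widetilde\W_k(\nabla\w_k)\,dx-\int_{U\setminus U_{a-3t}}\widetilde\W_k(\nabla\w_k)\,dx+\int_{D^-}\widetilde\W_k(\nabla\z_k^-)\,dx .
\end{aligned}
\]
By \eqref{upper}, \eqref{tilde} and \eqref{layer}, the right side is at most $C\omega(t)\eps_k^2+o(\eps_k^2)$. Letting first $k\to\infty$ and then $t\to0$ proves \eqref{strong}.

\textbf{Step 5: conclusion.} Let $\A_k:=\nabla\Phi_k(0)$ and $\F_k':=\F_k\A_k\in\GG$. For large $k$ we have $|\F_k'-\F_k|\le C(C_2+1)\eps_k$. By \eqref{Vm}, \eqref{strong} and \eqref{ell},
\[
\begin{aligned}
\frac1{|B_\theta|}\int_{B_\theta}\V(\A_k^{-1}\nabla\y_k)\,dx&\le\frac C{|B_\theta|}\int_{B_\theta}\big(\V(\nabla\w_k)+|\A_k^{-1}\nabla\Phi_k(\w_k)-\I|^2\big)\,dx\\
&\le CC_2^2\theta^2\eps_k^2+o(\eps_k^2).
\end{aligned}
\]
The left side is the excess of the original map, on the ball reduced by the factor $\theta$, relative to $\F_k'$. The constants in this step depend only on $\W$ and $\K$. If $C_1$ is chosen larger than them, we reach a contradiction.
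\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
i) We may assume $\eps>0$. Apply Lemma \ref{decay} to a compact neighbourhood $\K'$ of $\K$ in $\GG$, and fix $\theta$ with $C_1\theta^2\le\theta^{2\gamma}$. Put $\eps':=(3+1/\eps_0)\eps$. For $x\in B_{r/2}(x_0)$ we have $E(x,r/2,\F)\le(\eps')^2$. Also, $\theta^nr\|\f\|_{L^\infty}\le\eps_0\theta^{\gamma n}\eps'$ for all $n\ge0$.

If $\eps_*$ is small, induction gives matrices $\F_n=\F_n(x)\in\K'$, with $\F_0=\F$, such that
\[
|\F_{n+1}-\F_n|\le C_1\theta^{\gamma n}\eps',\qquad E(x,\theta^nr/2,\F_n)\le(\theta^{\gamma n}\eps')^2 .
\]
Indeed, the first bound gives $|\F_n-\F|\le C\eps$, which keeps $\F_n$ in $\K'$. By \eqref{V0}, the mean of $|\nabla\y-\F_n|^2$ over $B_{\theta^nr/2}(x)$ is at most $C\theta^{2\gamma n}\eps^2$. Campanato's characterization of H\"older spaces gives i).

ii) Let $x_0$ be a Lebesgue point of $\nabla\y$ and of $\W(\nabla\y)$, with $\F:=\nabla\y(x_0)\in\GG$. Almost every point is of this kind. By \eqref{Gm} and \eqref{W1},
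\[
\V(\F^{-1}\nabla\y)\le C(\F)\big(\min\{1,|\nabla\y-\F|^2\}+|\W(\nabla\y)-\W(\F)|\big).
\]
So $E(x_0,r,\F)\to0$ as $r\to0$. By i), near $x_0$ the map $\y$ is of class $C^1$ with gradient in $\GG$. Let $\Omega_0$ be the open set of all points with this property. At each of them the excess tends to zero, so i) applies for every $\gamma<1$.

In the compressible case, \eqref{EL} follows from the variations $\y+s\xi$ with $\xi\in C_c^\infty(\Omega_0,\R^3)$. In the incompressible case, restrict $\y$ to a small ball in $\Omega_0$ on which it is a diffeomorphism. Let $\boldsymbol\sigma:=(D\W(\nabla\y)\nabla\y^T)\circ\y^{-1}\in C^{0,\gamma}$. Composing $\y$ with flows shows that $\dv\boldsymbol\sigma+\f\circ\y^{-1}$ vanishes on divergence-free test fields. So it is a gradient $\nabla\widetilde\pi$. Then $\Delta\widetilde\pi=\dv\dv\boldsymbol\sigma+\dv(\f\circ\y^{-1})$, and $\widetilde\pi\in C^{0,\gamma}_{\rm loc}$ by Schauder estimates. Changing variables gives \eqref{EL} with $\pi:=\widetilde\pi\circ\y$.
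\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{lin}]
By the rigidity inequality of \cite{FJM}, there are $\mathbf R_h\in SO(3)$ with
\[
\|\nabla\y_h-\mathbf R_h\|_{L^2(\Omega)}^2\le C\int_\Omega\dist^2(\nabla\y_h,SO(3))\,dx\le C\int_\Omega\W(\nabla\y_h)\,dx .
\]
Compare $\y_h$ with the rigid motion $\mathbf R_hx+\mathbf c_h$ which has the same mean. The Poincar\'e and trace inequalities give
\[
\int_\Omega\W(\nabla\y_h)\,dx\le h\mathcal L(\y_h-\mathbf R_hx-\mathbf c_h)\le Ch\|\nabla\y_h-\mathbf R_h\|_{L^2(\Omega)} .
\]
On $SL(3)$ we have $\V(\F)\le C(\W(\F)+|\F-\I|^2)$. By frame indifference, it follows that $\int_\Omega\V(\mathbf R_h^T\nabla\y_h)\,dx\le Ch^2$.

The map $\y_h$ is a local minimizer for the force $h\f$. Let $\gamma<\gamma'<1$, and apply Theorem \ref{main} i) with $\K=SO(3)$ on finitely many fixed balls. For small $h$, the $C^{0,\gamma'}$ seminorm of $\nabla\vv_h$ is bounded, uniformly in $h$, on each ball of a finite cover of $\overline{\Omega'}$.

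The assumptions of \cite[Theorem 2.1]{MP} hold with exponent $2$. That theorem gives, along a subsequence of any vanishing sequence of values of $h$, weak $L^2$ convergence of $\mathbb E(\vv_h)$ to the strain of a minimizer of the linearized problem. This strain is unique, so $\mathbb E(\vv_h)\rightharpoonup\mathbb E(\vv_*)$ in $L^2(\Omega)$. The compact embedding of $C^{0,\gamma'}$ in $C^{0,\gamma}$ concludes the proof.
\end{proof}

\end{document}
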